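\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\calclayout

\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Mixing of Biased Adjacent-Transposition Chains]{Mixing Time and Spectral Gap of Biased Adjacent-Transposition Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every regular biased adjacent-transposition chain on $\Sn$ mixes in $O(n^4\log n)$ steps, from any initial permutation and with a constant that does not depend on the probabilities.
This gives the rapid-mixing form of Fill's conjecture, and the proof needs only one of his two monotonicity conditions.
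We also strengthen the spectral gap bound of Greaves and Zhu by a term that averages over triples of labels.
Using this, we disprove Fill's conjecture that the gap decreases along every segment from a regular probability vector to the uniform one: it can increase by a factor of order $n/\log n$.
The mixing bound rests on a family of functions that satisfy a discrete heat inequality at every permutation.
\end{abstract}

{\noindent \it Keywords:} mixing time, spectral gap, adjacent transposition, biased permutation, orthogonal projection.

{\noindent \it Mathematics Subject Classification (2020):} 60J10; 60C05.

\section{Introduction}

Shuffling by adjacent transpositions is well understood when all pairs of cards are treated alike.
The mixing time has order $n^3\log n$ without bias~\cite{W} and order $n^2$ with a constant bias~\cite{BBHM,LL}.
When the bias depends on the pair, mixing can take exponential time, even if every pair prefers the increasing order~\cite{BMRS}.

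In 2003, Fill~\cite{Fill} singled out the regular chains, whose biases are monotone in the labels, and conjectured that the uniform chain has the smallest spectral gap among them.
Greaves and Zhu~\cite{GZ} proved this in 2026, and the extremal chains were determined in~\cite{GZ,JM}.
Two related conjectures go beyond that theorem.
The first is the form in which Fill's problem is usually quoted~\cite{BMRS,GLV,MS}: regular chains mix in time polynomial in $n$.
The second is Fill's conjecture that the gap decreases as a regular chain is deformed linearly into the uniform one.
In this paper, we prove the first with the bound $O(n^4\log n)$, sharpen the theorem of Greaves and Zhu, and disprove the second.

\subsection{Biased adjacent-transposition chains}

Let $n\ge3$ and $[n]:=\{1,\dots,n\}$.
A \emph{probability vector} $\mathbf p$ consists of numbers $p_{i,j}\in(0,1)$, for distinct $i,j\in[n]$, with $p_{i,j}+p_{j,i}=1$.
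For $x=(x_1,\dots,x_n)\in\Sn$, let $x^{\tau_r}$ be the result of exchanging $x_r$ and $x_{r+1}$.
The \emph{elementary transition matrices} $\mathsf E_r$ and the \emph{transition matrix} $K$ are given by
\[
\mathsf E_rf(x):=p_{x_r,x_{r+1}}f(x)+p_{x_{r+1},x_r}f(x^{\tau_r}),
\qquad
K:=\frac1{n-1}\sum_{r=1}^{n-1}\mathsf E_r .
\]
The chain is reversible for $\mu(x):=Z^{-1}\prod_{u<v}p_{x_u,x_v}$, where $Z$ normalises.
Its \emph{spectral gap} $\lambda_K$ is the smallest positive eigenvalue of $I-K$, and its \emph{mixing time} is
\[
\tmix(\varepsilon):=\min\Bigl\{t:\max_{x}\|K^t(x,\cdot)-\mu\|_{\TV}\le\varepsilon\Bigr\}.
\]
Consider the conditions
\begin{align}
p_{i,j}&\ge\tfrac12, && 1\le i<j\le n,\label{eq:r1}\\
p_{i-1,j}&\ge p_{i,j}, && 2\le i<j\le n,\label{eq:r2}\\
p_{i,j+1}&\ge p_{i,j}, && 1\le i<j\le n-1.\label{eq:r3}
\end{align}
We call $\mathbf p$ \emph{regular} if all three hold.
Following~\cite{BMRS,MS}, we call it \emph{weakly monotone} if \eqref{eq:r1} and at least one of the other two hold.
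The \emph{uniform} vector $\mathbf p_*$ has every entry $1/2$, and its spectral gap is $\lambda_*:=(1-\cos(\pi/n))/(n-1)$~\cite{W}.

For distinct labels $i,j,k$, put
\[
m_{i,j,k}:=\sqrt{p_{i,j}p_{j,k}p_{k,i}+p_{k,j}p_{j,i}p_{i,k}},
\]
which is symmetric in the three labels, and let $m_{\mathbf p}$ be the largest of these numbers.
The main theorem of Greaves and Zhu~\cite[Theorem~1.1]{GZ} states that, for every $\mathbf p$,
\begin{equation}\label{eq:GZ}
\lambda_K\ge\frac{1-2m_{\mathbf p}\cos(\pi/n)}{n-1}.
\end{equation}
If $\mathbf p$ is weakly monotone, then $m_{\mathbf p}\le1/2$ (see Lemma~\ref{lem:triple}), and so $\lambda_K\ge\lambda_*$.

\subsection{Main results}

For regular chains, the standard passage from \eqref{eq:GZ} to total variation gives $\tmix(1/4)=O(n^5\log(1/p_{\min}))$, where $p_{\min}$ is the smallest entry of $\mathbf p$.
Our main theorem removes both the dependence on $\mathbf p$ and a factor of $n$.

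\begin{theorem}\label{thm:mix}
Let $n\ge3$ and $0<\varepsilon<1$.
If $\mathbf p$ is weakly monotone, then
\[
\tmix(\varepsilon)\le n^4\log\frac{8n^3}{\varepsilon}.
\]
If $\mathbf p$ is regular, then moreover
\[
\tmix(\varepsilon)\le\Bigl(n^3+\frac{2n}{\lambda_K}\Bigr)\log\frac{8n^3}{\varepsilon}.
\]
\end{theorem}

Our second result strengthens \eqref{eq:GZ} itself.
That bound is governed by the single worst triple, so for a regular vector it gives only $\lambda_*$ once three labels are mutually unbiased.
We add a term in which one label of the triple is drawn at random.

For $S\subseteq[n]$ with $|S|=k\ge2$, let $K_S$ and $\mu_S$ be the transition matrix and stationary measure of the chain on orderings $y=(y_1,\dots,y_k)$ of $S$.
Put $g_k:=\min_{|S|=k}(k-1)\lambda_{K_S}$ and, for $m\ge m_{\mathbf p}$, define
\[
\sigma_k(m):=\min_{S,a,b,j}\ \sum_y\mu_S(y)\min\{m-m_{a,b,y_j},\,g_k\}\ \ge0 .
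\]
The outer minimum is over $k$-sets $S$, distinct labels $a,b\notin S$, and $j\in\{1,k\}$.

\begin{theorem}\label{thm:gap}
For every probability vector $\mathbf p$, every $m\ge m_{\mathbf p}$ and every integer $k$ with $2\le k\le n/2-1$,
\[
\lambda_K\ge\frac{1-2m\cos(\pi/n)+\frac14\sigma_k(m)}{n-1}.
\]
\end{theorem}

The choice $m=m_{\mathbf p}$ contains \eqref{eq:GZ}.
The next corollary shows that the new term can be the dominant one.

\begin{corollary}\label{cor:gap}
Let $\mathbf p$ be regular, let $d\ge1$ be an integer with $n\ge16d+2$, and let $\delta\ge0$.
Suppose that $p_{1,n}\le\frac12+\frac1{16d}$ and $p_{i,i+d}\ge\frac12+\delta$ for all $i\le n-d$.
Then $\lambda_K\ge\lambda_*+\delta^2/(60n)$.
\end{corollary}

For regular $\mathbf p$ and $\theta\in[0,1]$, let $K(\theta)$ be the transition matrix of $(1-\theta)\mathbf p+\theta\mathbf p_*$.
Fill~\cite[Stronger conjectures (d)]{Fill} conjectured that $\lambda_{K(\theta)}$ is non-increasing and convex in $\theta$.
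This would imply that the uniform chain is extremal, but both assertions are false.

\begin{theorem}\label{thm:counter}
There is a constant $c>0$ with the following property.
For every sufficiently large $n$, there are a regular probability vector $\mathbf p$ and a number $\theta\in(0,1)$ such that
\[
\lambda_{K(0)}\le\Bigl(1+\frac1n\Bigr)\lambda_*,
\qquad
\lambda_{K(\theta)}\ge\frac{cn}{\log n}\,\lambda_*,
\qquad
\lambda_{K(1)}=\lambda_* .
\]
\end{theorem}

\subsection{Proof strategy}

A spectral gap gives mixing from $x$ in time of order $\lambda_K^{-1}\log(1/\mu(x))$.
We show that the chain soon reaches permutations with $\log(1/\mu(x))=O(n\log n)$, whatever the probabilities are.
To each label and each cut between two positions we attach a non-negative function $\psi_r$, which is large when the label is badly out of order across the cut.
The key step is the pointwise inequality
\[
\mathsf E_r\psi_r\le\tfrac12(\psi_{r-1}+\psi_{r+1}).
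\]
The heat equation for height functions is Wilson's method~\cite{W}, and exponential transforms of heights are a standard tool for constant bias~\cite{LL}.
A burn-in phase was used by Gheissari, Lee and Vigoda~\cite{GLV}, and Mizgerd~\cite{Mi} controls inversions in self-organising lists by separating low labels from high ones.
Those two arguments compare with an exclusion process that has a single bias.
The functions $\psi_r$ instead treat all sizes of bias at once.

Theorem~\ref{thm:gap} follows the projection argument of~\cite{GZ}, in the form used by Jain and Mizgerd~\cite{JM}.
We retain the terms coming from distant positions, which are discarded in the proof of \eqref{eq:GZ}, and use them to average over a window of $k$ positions.
Using the gap of a window in this way is in the spirit of Knabe~\cite{Kn}.
A related local-to-global bound for path complexes appears in~\cite{LLO}.

For Theorem~\ref{thm:counter}, we interlace two sequences of groups of labels.
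Under a strong bias, each sequence sorts itself and the two then slide past each other almost freely, which produces a slow mode.
Under a weak bias, Corollary~\ref{cor:gap} rules out such a mode.

\subsection{Consequences and outlook}

Before~\cite{GZ}, polynomial mixing was known for special families.
These include biases depending only on the smaller label or on a tree~\cite{BMRS}, and chains whose labels fall into classes, with exponents $18$, $2k+6$ and $9$ under various hypotheses~\cite{HW,MS,MSS}.
The order $n^2$ was obtained in~\cite{GLV} for biases bounded away from $1/2$, without monotonicity.
Coester~\cite{Co} applied \eqref{eq:GZ} to self-organising lists with polynomially bounded weights.
A short truncation argument already turns \eqref{eq:GZ} into the uniform bound $O(n^5\log n)$ whenever $m_{\mathbf p}\le1/2$, and we record it as Proposition~\ref{prop:general}.
The functions $\psi_r$ are what save the further factor of $n$.

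The best possible bound over all regular vectors would be $O(n^3\log n)$, the order in the uniform case.
We do not prove this in general, and Theorem~\ref{thm:mix} exceeds it by a factor of $n$.
The theorem does give $O(n^3\log n)$ for regular chains with $\lambda_K\ge n^{-2}$.
By \eqref{eq:GZ}, this covers every regular vector with $m_{\mathbf p}\le\frac12-\frac1n$.
Our burn-in takes $O(n^3\log n)$ steps for every regular vector, so the remaining problem is to mix in that time from permutations with $\mu(x)\ge n^{-O(n)}$.

\section{Transitions and cuts}

We write $\langle f,g\rangle:=\sum_xf(x)g(x)\mu(x)$, with associated norm $\|\cdot\|$.
By concavity of the sine, $1-\cos(\pi/k)\ge4/k^2$ for all $k\ge2$.
In particular, $\lambda_*\ge4/n^3$.

\subsection{Elementary transition matrices}

Each $\mathsf E_r$ is an orthogonal projection, and $\mathsf E_r$ commutes with $\mathsf E_s$ when $|r-s|\ge2$~\cite[Lemmas~2.1 and~2.3]{GZ}.
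The same then holds for $\mathsf F_r:=I-\mathsf E_r$.
Thus the spectrum of $K$ lies in $[0,1]$, and the usual $\ell^2$ estimate~\cite[Chapter~12]{LP} reads
\begin{equation}\label{eq:l2}
\|K^t(x,\cdot)-\mu\|_{\TV}\le\tfrac12\,\mu(x)^{-1/2}e^{-\lambda_Kt}.
\end{equation}

For $1\le r\le n-2$, let $M_r$ denote multiplication by $m_{x_r,x_{r+1},x_{r+2}}$.
We need a weighted form of the local estimate in~\cite{GZ}.

\begin{lemma}\label{lem:angle}
For $1\le r\le n-2$, $\rho>0$ and $f\in\mathbb R^{\Sn}$,
\[
2\langle\mathsf F_rf,\mathsf F_{r+1}f\rangle\ge-\rho\,\langle\mathsf F_rf,M_r\mathsf F_rf\rangle-\rho^{-1}\langle\mathsf F_{r+1}f,M_r\mathsf F_{r+1}f\rangle .
\]
\end{lemma}

\begin{proof}
Partition $\Sn$ into the six-element orbits obtained by permuting positions $r,r+1,r+2$.
On an orbit with labels $i,j,k$ in these positions, the eigenvalues of $\mathsf F_r+\mathsf F_{r+1}$ are $0$, $2$ and $1\pm m_{i,j,k}$; see~\cite{Fill} and~\cite[Section~2]{JM}.
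By~\cite[Lemma~2.4]{GZ}, if $P,Q$ are orthogonal projections, $0\le m<1$, and the non-zero eigenvalues of $P+Q$ are at least $1-m$, then $\langle Pf,Qf\rangle\ge-m\|Pf\|\|Qf\|$.
Apply this on each orbit, use $2uv\le\rho u^2+\rho^{-1}v^2$, and sum.
\end{proof}

Next, we express $m_{i,j,k}$ in terms of the biases.

\begin{lemma}\label{lem:triple}
Let $i<j<k$.
If $\mathbf p$ is weakly monotone, then $m_{i,j,k}\le1/2$.
If $\mathbf p$ is regular, then
\[
\tfrac12-m_{i,j,k}\ge\bigl(\max\{p_{i,j},p_{j,k}\}-\tfrac12\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Put $\alpha=p_{i,j}-\frac12$, $\beta=p_{j,k}-\frac12$ and $\gamma=p_{i,k}-\frac12$.
Expanding gives
\[
\tfrac14-m_{i,j,k}^2=\alpha\gamma+\beta\gamma-\alpha\beta .
\]
In the weakly monotone case, $\alpha,\beta\ge0$ and $\gamma\ge\min\{\alpha,\beta\}$, so the right-hand side is non-negative.
In the regular case, $\gamma\ge\max\{\alpha,\beta\}$, so it is at least $\max\{\alpha,\beta\}^2$.
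Finally, $\frac12-m\ge\frac14-m^2$ for $0\le m\le\frac12$.
\end{proof}

\subsection{A lemma on cuts}\label{sec:cuts}

In this subsection, we assume \eqref{eq:r1} and \eqref{eq:r3}.
Fix $B\ge1$ and define
\[
\varphi(z):=\begin{cases}\log(1+e^{z-B}),&\text{if $\mathbf p$ is regular;}\\ e^{z-B},&\text{otherwise.}\end{cases}
\]
In both cases, $\varphi$ is positive, increasing and convex, and
\begin{equation}\label{eq:phi}
\varphi(0)\le e^{-B},\qquad\varphi(B)\ge\tfrac12,\qquad\varphi(z+w)\le e^w\varphi(z)\quad\text{for }w\ge0 .
\end{equation}
For the first choice of $\varphi$, the last property is Bernoulli's inequality.

Fix a label $\ell$, and give each label $i<\ell$ the weight
\[
w_i:=\min\{B,\,-\log(2p_{\ell,i})\}\ge0 .
\]
For $0\le r\le n$, define
\[
A_r(x):=|\{s\le r:x_s\ge\ell\}|,\qquad
W_r(x):=\sum_{s>r,\ x_s<\ell}w_{x_s},\qquad
\psi_r:=A_r\,\varphi(W_r).
\]
The value $\psi_r(x)$ depends only on the set $\{x_1,\dots,x_r\}$.
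Hence $\mathsf E_s\psi_r=\psi_r$ for $s\ne r$.
The following lemma deals with $s=r$, and is the main ingredient of Theorem~\ref{thm:mix}.

\begin{lemma}\label{lem:cut}
For $1\le r\le n-1$, we have $\mathsf E_r\psi_r\le\frac12(\psi_{r-1}+\psi_{r+1})$ at every permutation.
\end{lemma}

\begin{proof}
Fix $x$ and write $\{x_r,x_{r+1}\}=\{i,j\}$ with $i<j$.
Put $a=A_{r-1}(x)$ and $z=W_{r+1}(x)$.
The matrix $\mathsf E_r$ places these two labels in the order $(i,j)$ with probability $p_{i,j}$, and in the order $(j,i)$ otherwise.
There are three cases.

First, suppose that $\ell\le i<j$.
Then both sides equal $(a+1)\varphi(z)$.

Next, suppose that $i<\ell\le j$, and put $q=p_{j,i}$.
Then
\begin{align*}
\mathsf E_r\psi_r(x)&=(1-q)\,a\,\varphi(z)+q(a+1)\varphi(z+w_i),\\
\tfrac12\bigl(\psi_{r-1}(x)+\psi_{r+1}(x)\bigr)&=\tfrac12a\,\varphi(z+w_i)+\tfrac12(a+1)\varphi(z).
\end{align*}
Subtracting the second line from the first gives
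\[
-a\bigl(\tfrac12-q\bigr)\bigl(\varphi(z+w_i)-\varphi(z)\bigr)+\bigl(q\,\varphi(z+w_i)-\tfrac12\varphi(z)\bigr).
\]
By \eqref{eq:r1} and \eqref{eq:r3}, we have $q\le p_{\ell,i}\le\frac12$, so the first term is non-positive.
Also $qe^{w_i}\le\frac12$, so the second is non-positive by \eqref{eq:phi}.

Finally, suppose that $i<j<\ell$.
Here $A_{r-1}=A_r=A_{r+1}=a$, and it suffices to prove
\begin{equation}\label{eq:low}
p_{i,j}\varphi(z+w_j)+p_{j,i}\varphi(z+w_i)\le\tfrac12\bigl(\varphi(z)+\varphi(z+w_i+w_j)\bigr).
\end{equation}
If $w_i\ge w_j$, then by \eqref{eq:r1} the left-hand side is at most $\frac12(\varphi(z+w_i)+\varphi(z+w_j))$, and \eqref{eq:low} follows from convexity.
If $w_i<w_j$, then \eqref{eq:r2} fails, so $\varphi(z)=e^{z-B}$.
Moreover $w_i<B$, so \eqref{eq:r3} gives $e^{-w_i}=2p_{\ell,i}\le2p_{j,i}$.
Since $2-e^{-w_i}\le e^{w_i}$, we obtain
\begin{align*}
p_{i,j}e^{w_j}+p_{j,i}e^{w_i}
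&=e^{w_j}-p_{j,i}(e^{w_j}-e^{w_i})\\
&\le\tfrac12e^{w_j}(2-e^{-w_i})+\tfrac12\le\tfrac12(e^{w_i+w_j}+1).
\end{align*}
Multiplying by $e^{z-B}$ gives \eqref{eq:low}.
\end{proof}

\section{Mixing time}

\subsection{Weakly monotone probability vectors}

We keep the assumptions and notation of Section~\ref{sec:cuts}.
Let $G$ be the set of permutations $x$ such that, for every label $\ell$,
\begin{equation}\label{eq:good}
\prod_{\substack{i<\ell\\ i\text{ follows }\ell\text{ in }x}}2p_{\ell,i}>e^{-B}.
\end{equation}
We first bound the probability that the chain is outside $G$.

\begin{lemma}\label{lem:burn}
For every $x\in\Sn$ and $t\ge0$,
\[
K^t(x,\Sn\setminus G)\le2n^3e^{-B}+n^4\varphi(nB)\,e^{-\lambda_*t}.
\]
\end{lemma}

\begin{proof}
Fix $\ell$ and put $h_t(r)=K^t\psi_r(x)$.
Since $K^t$ has non-negative entries, Lemma~\ref{lem:cut} gives
\[
h_{t+1}(r)\le\frac{n-2}{n-1}\,h_t(r)+\frac{h_t(r-1)+h_t(r+1)}{2(n-1)}
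\qquad\text{for }1\le r\le n-1 .
\]
The function
\[
b_t(r):=ne^{-B}+\tfrac12n^2\varphi(nB)\,(1-\lambda_*)^t\sin(r\pi/n)
\]
satisfies the same recursion with equality.
Since $\psi_0=0$ and $\psi_n\le ne^{-B}$, we have $h_t\le b_t$ at $r=0$ and $r=n$.
For $1\le r\le n-1$, we have $\sin(r\pi/n)\ge2/n$, so $h_0(r)\le n\varphi(nB)\le b_0(r)$.
By induction, $h_t\le b_t$ for all $t$.

Suppose that \eqref{eq:good} fails for $\ell$ at a permutation $y$, and let $r$ be the position of $\ell$ in $y$.
Then $A_r(y)\ge1$.
Also $W_r(y)\ge B$: either one of its terms equals $B$, or $W_r(y)$ is minus the logarithm of the product in \eqref{eq:good}.
Hence $\psi_r(y)\ge\frac12$.
The lemma follows from Markov's inequality and a union bound over the $n^2$ pairs $(\ell,r)$.
\end{proof}

Permutations in $G$ have large stationary measure.

\begin{lemma}\label{lem:weight}
If $B\ge\log n$ and $x\in G$, then $\mu(x)\ge e^{-3nB}$.
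\end{lemma}

\begin{proof}
By \eqref{eq:r1}, the identity is a most likely permutation, so $\mu(\mathrm{id})\ge1/n!\ge e^{-nB}$.
The ratio $\mu(x)/\mu(\mathrm{id})$ is the product of $p_{\ell,i}/p_{i,\ell}$ over all $i<\ell$ such that $i$ follows $\ell$ in $x$.
Since $4p_{\ell,i}p_{i,\ell}\le1$, each factor is at least $(2p_{\ell,i})^2$.
By \eqref{eq:good}, the ratio is at least $e^{-2nB}$.
\end{proof}

We now combine the two lemmas with the spectral gap.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
The map $x\mapsto(n+1-x_n,\dots,n+1-x_1)$ carries the chain to the one with probabilities $p_{n+1-j,n+1-i}$, and it interchanges \eqref{eq:r2} and \eqref{eq:r3}.
We may therefore assume \eqref{eq:r1} and \eqref{eq:r3}.
Take $B=\log(8n^3/\varepsilon)$, so that $2n^3e^{-B}=\varepsilon/4$ and $4n^5/\varepsilon\le e^{2B}$.

If $\mathbf p$ is regular, then $\varphi(nB)\le nB\le ne^B$, and we put $t_1=\lceil3B/\lambda_*\rceil$.
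Otherwise $\varphi(nB)=e^{(n-1)B}$, and we put $t_1=\lceil(n+1)B/\lambda_*\rceil$.
In either case, Lemma~\ref{lem:burn} shows that the chain is in $G$ at time $t_1$ with probability at least $1-\varepsilon/2$.

Let $t_2=\lceil2nB/\lambda_K\rceil$.
By \eqref{eq:l2} and Lemma~\ref{lem:weight}, every $y\in G$ satisfies
\[
\|K^{t_2}(y,\cdot)-\mu\|_{\TV}\le\tfrac12e^{-nB/2}\le\varepsilon/2 .
\]
Hence $\tmix(\varepsilon)\le t_1+t_2$.

Recall that $\lambda_K\ge\lambda_*\ge4/n^3$.
In the regular case,
\[
t_1+t_2\le\tfrac34n^3B+\frac{2nB}{\lambda_K}+2\le\Bigl(n^3+\frac{2n}{\lambda_K}\Bigr)B\le n^4B .
\]
In the other case, $t_1+t_2\le\frac14(3n+1)n^3B+2\le n^4B$, as required.
\end{proof}

\subsection{Arbitrary probability vectors}

Without monotonicity, the dependence on $p_{\min}$ can still be removed, at the price of a larger power of $n$.
The proof is a truncation and coupling argument; a similar device is used in~\cite{Mi}.

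\begin{proposition}\label{prop:general}
For every probability vector, $\tmix(1/4)\le11n^2\lambda_K^{-1}\log(n/\lambda_K)$.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_K\le1$ and $\delta=(\lambda/n)^{10}$.
Move each $p_{i,j}$ to the nearest point of $[\delta,1-\delta]$, and let $K'$ and $\mu'$ belong to the resulting vector.
Conjugating $\mathsf E_r$ by $\operatorname{diag}(\mu)^{1/2}$ gives a direct sum of symmetric $2\times2$ blocks, with diagonal entries $p_{i,j},p_{j,i}$ and off-diagonal entries $\sqrt{p_{i,j}p_{j,i}}$.
The symmetrised forms of $K$ and $K'$ thus differ by at most $2\sqrt\delta\le\lambda/2$ in operator norm, and so $\lambda_{K'}\ge\lambda/2$.

The normalising constant $Z$ is the probability that a random tournament is transitive, so it is at most $1$.
Hence $\mu'(x)\ge\delta^{n^2/2}$ for every $x$.
With $T=\lceil n^2\lambda^{-1}\log(1/\delta)\rceil$, estimate \eqref{eq:l2} puts each row of $(K')^T$ within $1/16$ of $\mu'$ in total variation.
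Corresponding rows of $K^T$ and $(K')^T$ are within $T\delta\le11(\lambda/n)^7\le1/16$ of each other.
So every row of $K^T$ is within $1/8$ of $\mu'$.
The same holds for $\mu$, which is an average of these rows.
Therefore $\tmix(1/4)\le T$, and the bound follows.
\end{proof}

\section{Spectral gap and monotonicity}

\subsection{Lower bound on spectral gap}

We begin with an elementary inequality that replaces a non-negative potential by its mean.

\begin{lemma}\label{lem:average}
Let $h$ and $D$ be functions on a finite probability space, with $0\le D\le g$ for a constant $g$.
Then
\[
\tfrac12\mathbb E[Dh^2]+g\Var(h)\ge\tfrac14\mathbb E[D]\,\mathbb E[h^2].
\]
\end{lemma}

\begin{proof}
Put $\bar h=\mathbb E[h]$.
From $\bar h^2\le2h^2+2(h-\bar h)^2$, we get $\mathbb E[D]\bar h^2\le2\mathbb E[Dh^2]+2g\Var(h)$.
Add $\mathbb E[D]\Var(h)\le g\Var(h)$ and divide by $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
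Let $f\ne0$ be an eigenvector of $L:=\sum_r\mathsf F_r=(n-1)(I-K)$ with eigenvalue $\Lambda=(n-1)\lambda_K$, and put $f_r=\mathsf F_rf$.
Then $\sum_r\|f_r\|^2=\langle f,Lf\rangle>0$.
For $|r-s|\ge2$, the projections commute, so $\langle f_r,f_s\rangle=\|\mathsf F_sf_r\|^2$.
Hence
\[
\Lambda\sum_r\|f_r\|^2=\|Lf\|^2
=\sum_r\|f_r\|^2+2\sum_{r=1}^{n-2}\langle f_r,f_{r+1}\rangle+\sum_r\sum_{s:\,|s-r|\ge2}\|\mathsf F_sf_r\|^2 .
\]
Put $\omega_r=\sin(r\pi/n)$, so that $\omega_0=\omega_n=0$ and $\omega_{r-1}+\omega_{r+1}=2\cos(\pi/n)\,\omega_r$.
Let $D_r=m-M_r\ge0$ for $1\le r\le n-2$, and let $D_0=D_{n-1}=0$.
Applying Lemma~\ref{lem:angle} with $\rho=\omega_{r+1}/\omega_r$ yields
\begin{equation}\label{eq:bochner}
\bigl(\Lambda-1+2m\cos(\pi/n)\bigr)\sum_r\|f_r\|^2\ge\sum_rR_r,
\end{equation}
where
\[
R_r:=\frac{\omega_{r+1}}{\omega_r}\langle f_r,D_rf_r\rangle+\frac{\omega_{r-1}}{\omega_r}\langle f_r,D_{r-1}f_r\rangle+\sum_{s:\,|s-r|\ge2}\|\mathsf F_sf_r\|^2 .
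\]
Every term of $R_r$ is non-negative.
It remains to show that $R_r\ge\frac14\sigma_k(m)\|f_r\|^2$.

Suppose that $r\le n/2$.
Then $\omega_{r+1}/\omega_r\ge\cos(\pi/n)\ge\frac12$ and $r+k+1\le n$, so
\[
R_r\ge\tfrac12\langle f_r,D_rf_r\rangle+\sum_{s=r+2}^{r+k}\|\mathsf F_sf_r\|^2 .
\]
Condition $\mu$ on all entries outside positions $r+2,\dots,r+k+1$.
This fixes $a=x_r$, $b=x_{r+1}$ and the set $S$ of labels in those $k$ positions, and the ordering $y$ of $S$ has law $\mu_S$.
On this fibre, $D_r=m-m_{a,b,y_1}$, and $\sum_{s=r+2}^{r+k}\mathsf F_s$ acts as $(k-1)(I-K_S)$.
Writing $h$ for the restriction of $f_r$, the conditional expectation of $\sum_{s=r+2}^{r+k}(\mathsf F_sf_r)^2$ is therefore at least $g_k\Var_{\mu_S}(h)$.
Apply Lemma~\ref{lem:average} with $g=g_k$ and $D=\min\{D_r,g_k\}$, whose mean is at least $\sigma_k(m)$.
Averaging over the fibres gives $R_r\ge\frac14\sigma_k(m)\|f_r\|^2$.

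If $r>n/2$, then $\omega_{r-1}/\omega_r\ge\frac12$.
The same argument applies to positions $r-k,\dots,r-1$, where now $D_{r-1}=m-m_{a,b,y_k}$.
The theorem follows from \eqref{eq:bochner}.
\end{proof}

For weak biases, each end of a window is close to uniformly distributed, and this gives the corollary.

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take $k=8d$ and $m=1/2$.
By Lemma~\ref{lem:triple} and \eqref{eq:GZ} applied to $k$-sets, $g_k\ge4/k^2\ge\delta^2$, since $\delta\le1/(2k)$.
Fix $S$, $a$, $b$ and $j$ as in the definition of $\sigma_k$.

By regularity, every ratio $p_{u,v}/p_{v,u}$ is at least $(k-1)/(k+1)$.
Thus, removing a given label $c$ from an ordering of $S$ and reinserting it in position $j$ multiplies the weight by at least $(\frac{k-1}{k+1})^{k-1}\ge e^{-2}$.
This operation is $k$-to-one, so $\mu_S(y_j=c)\ge e^{-2}/k$.

At least $k/2$ labels $c\in S$ satisfy both $|c-a|\ge d$ and $|c-b|\ge d$.
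For each of these, regularity and Lemma~\ref{lem:triple} give $\frac12-m_{a,b,c}\ge\delta^2$.
Hence $\sigma_k(1/2)\ge\delta^2/(2e^2)$.
Since $8e^2<60$, Theorem~\ref{thm:gap} completes the proof.
\end{proof}

\subsection{Failure of monotonicity}

In this section, $n$ is large and $N:=\lceil3\sqrt{n\log n}\rceil+1$.
Take $\lceil n/2\rceil$ red cards and $\lfloor n/2\rfloor$ blue cards, and number the cards of each colour $1,2,\dots$.
The \emph{level} of card number $j$ is the integer $a$ with $(a-2)N<j\le aN$ that is odd for a red card and even for a blue card.
Each level contains at most $2N$ cards.

Label the cards by $[n]$ in non-decreasing order of level.
For $0\le\delta<\frac12$ and $i<j$, define
\[
p^{\delta}_{i,j}:=\begin{cases}\frac12+\delta,&\text{if the level of $j$ exceeds that of $i$ by at least $2$;}\\ \frac12,&\text{otherwise.}\end{cases}
\]
The vector $\mathbf p^\delta$ is regular.
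Denote its spectral gap by $\lambda(\delta)$.
We show that this gap is almost minimal when the bias is very strong.

\begin{lemma}\label{lem:slow}
For large $n$, we have $\limsup_{\delta\to1/2}\lambda(\delta)\le\lambda_*/(1-8n^{-3/2})$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of permutations in which the cards of each colour appear in non-decreasing order of level, and let $\nu$ be uniform on $\Omega$.
Every arrangement of the colours arises equally often in $\Omega$.
So the colour sequence has the same law under $\nu$ as under the uniform measure on $\Sn$.

Let $\Omega_0\subseteq\Omega$ be the set of permutations in which no card precedes a card whose level is lower by at least $2$.
Put $\nu_0=\nu(\cdot\mid\Omega_0)$ and $\eta=\nu(\Omega\setminus\Omega_0)$.
If $x\in\Omega\setminus\Omega_0$, then some card of level $b$ precedes a card of the other colour and of level $a\le b-3$.
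The prefix of $x$ ending at the former card contains more than $(b-2)N\ge(a+1)N$ cards of its colour, and fewer than $aN$ of the other.
Thus the two colour counts differ by more than $N$ on some prefix.

On any fixed prefix, the red count minus the blue count has mean in $[0,1]$.
Hoeffding's inequality for sampling without replacement~\cite{Ho} and a union bound over prefixes give
\[
\eta\le2n\exp\Bigl(-\frac{(N-1)^2}{2n}\Bigr)\le2n^{-7/2}.
\]

For a probability measure $\rho$ on $\Sn$, define
\[
F(x):=\sum_{r:\ x_r\text{ is red}}\cos\frac{(2r-1)\pi}{2n},
\qquad
\mathcal D(\rho):=\frac1{4(n-1)}\sum_{r=1}^{n-1}\sum_x\rho(x)\bigl(F(x^{\tau_r})-F(x)\bigr)^2 .
\]
The function $F$ is a sum of Wilson's single-card eigenvectors~\cite{W}, so it is an eigenvector of the uniform chain with eigenvalue $1-\lambda_*$.
Since it depends only on the colour sequence, $\mathcal D(\nu)=\lambda_*\Var_\nu(F)$.
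The $n$ cosines have sum $0$ and sum of squares $n/2$, so
\[
\Var_\nu(F)=\frac{\lceil n/2\rceil\lfloor n/2\rfloor}{2(n-1)}\ge1 .
\]
As $\nu\ge(1-\eta)\nu_0$, we have $(1-\eta)\mathcal D(\nu_0)\le\mathcal D(\nu)$.
Bounding $\Var_\nu(F)$ by the second moment about the $\nu_0$-mean of $F$, and using $|F|\le n$, we also have
\[
(1-\eta)\Var_{\nu_0}(F)\ge\Var_\nu(F)-4n^2\eta\ge(1-8n^{-3/2})\Var_\nu(F).
\]

Now let $\delta\to1/2$, with $n$ fixed.
The stationary measure of $\mathbf p^\delta$ converges to $\nu_0$, and $p^\delta_{x_{r+1},x_r}\le\frac12$ for all $x\in\Omega_0$ and all $r$.
Hence the Dirichlet form $\langle F,(I-K)F\rangle$ has limit at most $\mathcal D(\nu_0)$.
The variational formula for the spectral gap gives
\[
\limsup_{\delta\to1/2}\lambda(\delta)\le\frac{\mathcal D(\nu_0)}{\Var_{\nu_0}(F)}\le\frac{\lambda_*}{1-8n^{-3/2}},
\]
as required.
\end{proof}

It remains to compare this with a weak bias.

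\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Put $d=4N$ and $\delta_0=1/(16d)$.
Two consecutive levels contain at most $d$ cards, so $p^{\delta_0}_{i,i+d}=\frac12+\delta_0$ for every $i\le n-d$.
For large $n$, we have $n\ge16d+2$, and Corollary~\ref{cor:gap} gives $\lambda(\delta_0)\ge\delta_0^2/(60n)$.
Since $d^2=O(n\log n)$ and $\lambda_*=O(n^{-3})$, there is an absolute constant $c>0$ such that
\[
\lambda(\delta_0)\ge\frac{cn}{\log n}\,\lambda_* .
\]
By Lemma~\ref{lem:slow}, for large $n$ we may choose $\delta_1\in(\delta_0,\frac12)$ with $\lambda(\delta_1)\le(1+1/n)\lambda_*$.
Take $\mathbf p=\mathbf p^{\delta_1}$ and $\theta=1-\delta_0/\delta_1$.
Then $(1-\theta)\mathbf p+\theta\mathbf p_*=\mathbf p^{\delta_0}$, which proves the theorem.
\end{proof}

\end{document}
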